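\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{defn}[proposition]{Definition}
\numberwithin{equation}{section}

\title{Rapid decay for Helly groups and some Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that all Helly groups, and all Garside groups of finite or infinite type, have the rapid decay property. So do the Artin groups of spherical, Euclidean or FC type, and those of rank three. The key result is that the norm of a positive convolution operator is carried, up to a polynomial factor, by walks of bounded length with a common centre. For these groups this provides the analytic half of Lafforgue's approach to the Baum-Connes conjecture.
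\end{abstract}

\section{Introduction}
Let $G$ be a discrete group. According to the Baum-Connes conjecture \cite{BCH}, the assembly map
$$\mu_i: K_i^G(\underline{E}G)\longrightarrow K_i(C^*_r(G)),\qquad i=0,1,$$
is bijective. Its domain is topological and can often be determined. S\'anchez-Garc\'\i a \cite{SG} did so for even Coxeter groups, by cutting the Davis complex into Coxeter cells. To learn something about $C^*_r(G)$ from such a calculation one needs an analytic input. For Coxeter groups this is the Haagerup property \cite{BJS,HK}.

The same Coxeter cells assemble into the Salvetti complex, whose fundamental group is the Artin group of the Coxeter system. Here the analytic input is missing in general, as the Haagerup property is known for few Artin groups. The other main approach to the conjecture is due to Lafforgue \cite{Laf02} and has two halves. One half studies assembly maps with values in the $K$-theory of certain Banach completions of $\C G$. The other half compares these completions with $C^*_r(G)$. It rests on the \emph{rapid decay} property: the operator norm of a function supported in a ball of radius $n$ is at most a polynomial in $n$ times its $\ell^2$-norm.

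Rapid decay is known, among others, for free groups \cite{Haa}, hyperbolic groups \cite{Jol,dlH}, cocompactly cubulated groups and Coxeter groups \cite{CR}, mapping class groups and hence braid groups \cite{BM}, many Artin groups of large type \cite{CHR}, and some lattices of rank two \cite{RRS,Laf00,BN}. The case of Artin groups is one of the open problems in Chatterji's survey \cite{Cha}.

In this article we establish rapid decay for two large classes of nonpositively curved groups. The first consists of the Garside groups, where the Garside element may have infinitely many divisors (Theorem \ref{thm:garside}). The second consists of the Helly groups, that is, the groups acting properly and cocompactly on a graph whose balls have the Helly property (Theorem \ref{thm:helly}). This class contains the hyperbolic groups, the cocompactly cubulated groups and the finitely presented graphical $C(4)$--$T(4)$ groups \cite{CCGHO}, as well as the weak Garside groups of finite type \cite{HO}. We then prove that an Artin group has rapid decay whenever its standard parabolic subgroups without infinite labels embed in Garside groups (Theorem \ref{thm:artin}). This covers the spherical, Euclidean and FC types and rank three.

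We do not treat all Artin groups, and we do not prove the other half of Lafforgue's programme. So we obtain the Baum-Connes conjecture itself only for those of our groups for which that half is already known (Section \ref{sec:K}).

Earlier proofs of rapid decay mostly study triangles. They either find a point close to all three sides (see \cite{Sap}) or, following Ramagge, Robertson and Steger \cite{RRS}, apply the Cauchy-Schwarz inequality to pairs of flat triangles with a common side. We use walks instead. A family of walks has small norm if each walk determines one and the same centre. Starting from a family of large norm, we move a tentative centre towards it. Whenever adjacent walks disagree about the next move, we concatenate them, and the geometry allows this to happen only a bounded number of times. Two classical ideas are used on the way. Lemma \ref{lem:classes} is a version of the Cotlar-Stein lemma for positive matrices. Section \ref{sec:loc} proves a form of operator norm localization \cite{CTWY}, by multiplying Hellinger affinities as in Kakutani's theorem on product measures \cite{Kak}.

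\section{Preliminaries}
\subsection{Rapid decay}
A \emph{length function} is a map $\ell:G\to[0,\infty)$ with $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$. Its balls need not be finite. For $f\in\C G$ we write $\|f\|_*$ for the norm of convolution by $f$ on $\ell^2(G)$. The group has \emph{rapid decay with respect to $\ell$} if there are constants $C$ and $D$ such that
$$\|f\|_*\le Cn^D\,\|f\|_2$$
for all integers $n\ge1$ and all $f\in\C G$ supported in $\{\ell\le n\}$. It suffices to check this for $f$ nonnegative and symmetric, since we may replace $f(g)$ by $|f(g)|+|f(g^{-1})|$.

For a finitely generated group, \emph{rapid decay} refers to a word length. A word length dominates every other length function up to a multiplicative constant. Hence, if $G$ has rapid decay with respect to some $\ell$, all its finitely generated subgroups have rapid decay.

\subsection{Garside lattices}\label{sec:lattices}
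The following structure appears, for instance, in \cite{Hae}.

\begin{defn}
A \emph{Garside lattice} is a lattice $(L,\le)$ with an order automorphism $x\mapsto x+1$, whose powers are written $x\mapsto x+t$, such that
\begin{itemize}
\item[(i)] $x\le x+1$ for all $x$;
\item[(ii)] for all $x,y$ there is $t$ with $y\le x+t$;
\item[(iii)] there is $N$ such that every chain in an interval $[x,x+1]$ has at most $N$ elements.
\end{itemize}
\end{defn}

We give $L$ the metric $d(x,y)=\min\{t\ge0: x-t\le y\le x+t\}$. Groups will act on $L$ by order automorphisms commuting with $x\mapsto x+1$.

\medskip\noindent\textbf{Examples:}
\begin{enumerate}
\item[(1)] By a \emph{Garside group} we mean the group of fractions $G$ of a Garside monoid $G^+$ \cite{DDGKM}. We allow the Garside element $\Delta$ to have infinitely many divisors, as in \cite{MS}, but chains of divisors must have bounded length. Put $x\le y$ if $x^{-1}y\in G^+$, and $x+1=x\Delta$. Then $G$ is a Garside lattice, on which it acts freely by left multiplication. Finite products of Garside groups are Garside groups.
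\item[(2)] Let $Y$ be a tree, not necessarily locally finite, with a proper colouring $\epsilon$ of its vertices by $\Z/2$. Let $L(Y)$ be the set of pairs $(y,r)$, with $y$ a vertex and $r\in\Z$ congruent to $\epsilon(y)$. Put $(y,r)\le(y',r')$ if $d(y,y')\le r'-r$, and $(y,r)+1=(y,r+2)$. The join of two incomparable pairs is $(z,t)$, where $2t=d(y,y')+r+r'$ and $z$ is the vertex of $[y,y']$ at distance $t-r$ from $y$. Meets exist by the symmetry $r\mapsto-r$. Thus $L(Y)$ is a Garside lattice with $N=3$.
\end{enumerate}

\subsection{Helly graphs}
We identify a connected graph $X$ with its vertex set and write $B(x,r)$ for the closed ball of integer radius $r\ge0$. Two balls $B(x,r)$ and $B(y,s)$ meet if and only if $d(x,y)\le r+s$. The graph is \emph{Helly} if every family of pairwise intersecting balls has a common vertex. A \emph{Helly group} is a group acting properly and cocompactly on a locally finite Helly graph \cite{CCGHO}.

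A nonempty intersection of balls will be called a \emph{round set}. In a Helly graph, pairwise intersecting round sets have a common vertex. In particular, given a vertex $c$ and a round set $D$, we can fix a vertex
\begin{equation}\label{eq:gate}
\gamma(c,D)\in D\quad\text{that lies in every round set containing $c$ and meeting $D$.}
\end{equation}

\section{Norm estimates for systems of walks}
From now on $f\in\C G$ is nonzero, nonnegative and symmetric, and $\lambda=\|f\|_*$. The symmetric matrix $F(x,y)=f(x^{-1}y)$ has norm $\lambda$ on $\ell^2(G)$.

A \emph{walk} of length $k\ge1$ is a sequence $w=(v_0,\dots,v_k)$ in $G$ whose weight $F(w)=\prod_iF(v_{i-1},v_i)$ is positive. The group acts freely on walks by left translation, preserving weights. Let $\V$ be a finite set of walks of the same length. We write $F_\V(x,y)$ for the total weight of the walks in $\V$ from $x$ to $y$, and $\|\V\|$ for the operator norm of $F_\V$. If $\V$ is nonempty we call it a \emph{system}.

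The norm is monotone in $\V$ and invariant under translation. Since $\lambda$ is the supremum of the norms of the finite submatrices of $F$, there is a system of length one and norm at least $\lambda/2$. By the Perron-Frobenius theorem, every system has nonnegative, finitely supported unit vectors $\phi,\psi$ with
\begin{equation}\label{eq:perron}
F_\V\,\psi=\|\V\|\,\phi,\qquad F_\V^{t}\,\phi=\|\V\|\,\psi .
\end{equation}

\subsection*{An upper bound}
\begin{lemma}\label{lem:count}
If $\V$ has length $k$ and every $G$-orbit of walks meets $\V$ at most $b$ times, then $\|\V\|\le b\,\lambda^{k-1}\|f\|_2$.
\end{lemma}
\begin{proof}
Each orbit contains exactly one walk starting at $1$, and the walks of length $k$ from $1$ to $g$ have total weight $f^{*k}(g)$. Hence $\sum_xF_\V(x,xg)\le b\,f^{*k}(g)$. Bounding the operator norm by the Hilbert-Schmidt norm,
$$\|\V\|^2\le\sum_g\Big(\sum_xF_\V(x,xg)\Big)^2\le b^2\|f^{*k}\|_2^2\le b^2\lambda^{2k-2}\|f\|_2^2 .\qedhere$$
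\end{proof}

We therefore look for a system of bounded length $k$, with norm at least $\lambda^k$ divided by a polynomial, that meets each orbit a bounded number of times.

\subsection*{Doubles}
Write $w^{-}$ for the reverse of $w$. Two walks $w,w'\in\V$ with the same last vertex concatenate to a walk $w\,w'^{-}$, which we call of the \emph{first kind}. Two walks with the same first vertex give a walk $w^{-}w'$ of the \emph{second kind}. In both cases $w$ and $w'$ are the \emph{halves}. The set of all walks of the first kind has matrix $F_\V F_\V^t$, and so has norm $\|\V\|^2$.

A \emph{double} of $\V$ is a system $\D$ of such walks, all of the same kind. For $K\ge1$ we call it a \emph{$K$-double} if $\|\D\|\ge\|\V\|^2/K$. If $\W$ is obtained from $\V$ by $j$ successive $K$-doubles, then $\|\W\|/K\ge(\|\V\|/K)^{2^j}$ by induction, so
\begin{equation}\label{eq:doubles}
\|\W\|\ge(\|\V\|/K)^{2^j}.
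\end{equation}
Each $\omega\in\W$ is then made of $2^j$ walks of $\V$, its \emph{constituents}. If $\omega$ and $g\omega$ both lie in $\W$, the constituents of $g\omega$ are the $g$-translates of those of $\omega$, in the same order.

\begin{lemma}\label{lem:classes}
Let a system $\V$ be partitioned into classes $\V_a$. Let $\D$, respectively $\D'$, be the set of walks of the first, respectively second, kind whose halves lie in different classes. Then
$$\max_a\|\V_a\|\ \ge\ \|\V\|-\frac{\|\D\|+\|\D'\|}{\|\V\|}.$$
\end{lemma}
\begin{proof}
Put $\beta=\|\V\|$ and take $\phi,\psi$ as in \eqref{eq:perron}. Give the walk $w=(v_0,\dots,v_k)\in\V$ the mass $\phi(v_0)F(w)\psi(v_k)/\beta$. The walks ending at $y$ have total mass $\psi(y)^2$, so this is a probability measure.

Let $p_a(y)$ be the mass of the walks in $\V_a$ ending at $y$, and choose a class $a^+(y)$ maximizing it. If $\psi(y)>0$, the walks ending at $y$ and lying outside that class have mass
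$$\psi(y)^2-\max_ap_a(y)\ \le\ \psi(y)^2-\frac{\sum_ap_a(y)^2}{\psi(y)^2}\ =\ \frac{\sum_{a\ne a'}p_a(y)p_{a'}(y)}{\psi(y)^2}.$$
The sum of the right hand side over these $y$ is at most $\langle F_\D\phi,\phi\rangle/\beta^2\le\|\D\|/\beta^2$. Choose classes $a^-(x)$ for first vertices in the same way, using $\D'$.

Let $\V'$ be the set of walks whose class equals both $a^-(v_0)$ and $a^+(v_k)$. Its mass is at least $1-(\|\D\|+\|\D'\|)/\beta^2$, and $\|\V'\|\ge\langle F_{\V'}\psi,\phi\rangle$ is at least $\beta$ times this mass. Finally, the matrices of the sets $\V'\cap\V_a$ occupy pairwise disjoint sets of rows and of columns. Hence $\|\V'\|=\max_a\|\V'\cap\V_a\|$.
\end{proof}

\begin{proposition}\label{prop:words}
Let $R\ge1$, and assign to each walk of a system $\V$ a word of length at most $R$ in an arbitrary alphabet. Then there are a word $\sigma$ and a $16R$-double $\D$ of $\V$ such that, for every walk in $\D$, the longest common prefix of the words of its two halves is $\sigma$.
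\end{proposition}
\begin{proof}
Pad all words to length $R$ with a new blank letter, and put $\V_0=\V$. Suppose that $t<R$ and that we have a subsystem $\V_t$ whose words share their first $t$ letters, with $\|\V_t\|\ge(1-t/2R)\|\V\|$. Partition $\V_t$ according to the next letter.

If one of the two sets in Lemma \ref{lem:classes} has norm at least $\|\V_t\|^2/4R$, then it is the required double, because $\|\V_t\|\ge\|\V\|/2$. Otherwise some class has norm at least $(1-1/2R)\|\V_t\|$, and we call it $\V_{t+1}$.

If we reach $\V_R$, all its words are equal. We then take for $\D$ all walks of the first kind with halves in $\V_R$, which has norm $\|\V_R\|^2\ge\|\V\|^2/4$.
\end{proof}

\section{Localization}\label{sec:loc}
To apply Proposition \ref{prop:words} we must first confine a system to a region of polynomial radius. One argument serves for both kinds of space.

\begin{defn}
Let $X$ be a metric space with integer distances. A \emph{descent structure of height $N$} on $X$ consists of the following data. For $c\in X$ and $r\ge0$ we have sets $E(c,r)\subset X$, increasing in $r$, such that every finite set lies in one of them. For each $c$ we have a poset $P_c$ whose chains have at most $N$ elements, and maps $U_c:X\times\Z\to P_c$ and $e_c:P_c\to X$. We require:
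\begin{itemize}
\item[(D1)] $U_c(x,\theta)\le U_c(x',\theta')$ whenever $\theta'\ge\theta+d(x,x')$;
\item[(D2)] if $x\in E(c,r)$ and $0\le\theta\le r-2$, then $x\in E\big(e_c(U_c(x,\theta)),\,r-1\big)$.
\end{itemize}
\end{defn}

In $\Z^n$ with the $\ell^\infty$-metric, one should think of $U_c(x,\theta)$ as the instruction to move $c$ one step towards $x$ in the coordinates where they differ by more than $\theta$.

\begin{lemma}\label{lem:structures}
\begin{itemize}
\item[(a)] A Garside lattice has a descent structure of height $N$ with $E(c,r)=[c-r,c]$.
\item[(b)] A Helly graph with degrees at most $q$ has a descent structure of height $q+2$ with $E(c,r)=B(c,r)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $P_c=[c-1,c]$, let $e_c$ be the inclusion, and put
$$U_c(x,\theta)=\big(c\wedge(x+\theta)\big)\vee(c-1).$$
Condition (D1) is clear. If $x\le c\le x+r$ and $0\le\theta\le r-2$, then $x\le U_c(x,\theta)\le x+r-1$, which is (D2).

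(b) Let $P_c$ be the set of subsets of $B(c,1)$, and let $e_c$ pick a vertex from each nonempty subset. Define $U_c(x,\theta)$ as the set of $u\in B(c,1)$ such that
$$d(z,u)<d(z,c)\quad\text{for every $z$ with}\quad d(z,c)>d(z,x)+\theta .$$
Condition (D1) follows from the triangle inequality. For $\theta\ge0$, the balls $B(z,d(z,c)-1)$ occurring here all contain $x$ and all meet $B(c,1)$. So $U_c(x,\theta)$ is nonempty by the Helly property. Let $u$ belong to it. If $d(x,c)>\theta$, taking $z=x$ gives $d(x,u)<d(x,c)$. Otherwise $d(x,u)\le\theta+1$. This proves (D2).
\end{proof}

\begin{proposition}\label{prop:loc}
Let $X$ have a descent structure of height $N$, and let $v\mapsto\bar v$ be any map $G\to X$. Let $m\ge1$ be an integer and $\V$ a system of length $k$ whose walks satisfy $d(\bar v_0,\bar v_k)\le m$. Put $R=128N^3m^2$. Then there are $c\in X$ and a subsystem of norm at least $\|\V\|/2$ whose walks satisfy $\bar v_0,\bar v_k\in E(c,R)$.
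\end{proposition}
\begin{proof}
Firstly, fix $c\in X$ and $r>R$. For $x\in X$ and $U\in P_c$, let $t_x(U)$ be the number of $\theta\in\{0,\dots,r-2\}$ with $U_c(x,\theta)=U$. By (D1), the function $U_c(x,\cdot)$ is monotone, so it takes at most $N$ values. Hence $\|t_x\|_2\ge(r-1)/\sqrt N$.

Suppose $d(x,x')\le m$. Then $U_c(x',\theta)$ and $U_c(x,\theta)$ both lie between $U_c(x,\theta-m)$ and $U_c(x,\theta+m)$, and these two bounds coincide for all but at most $2mN$ values of $\theta$. So $\|t_x-t_{x'}\|_2\le4mN$. The unit vectors $\kappa_x^{c,r}=t_x/\|t_x\|_2$ therefore differ by at most $8mN^{3/2}/(r-1)$, that is,
\begin{equation}\label{eq:affinity}
\langle\kappa^{c,r}_x,\kappa^{c,r}_{x'}\rangle\ge1-\frac{32N^3m^2}{(r-1)^2}.
\end{equation}

Secondly, choose $R_0>R$ and $c_{R_0}$ such that $E(c_{R_0},R_0)$ contains the images of all endpoints of walks in $\V$. Consider the sequences $s=(U_{R_0},\dots,U_{R+1})$ in which $U_r\in P_{c_r}$ and $c_{r-1}=e_{c_r}(U_r)$. Define
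$$\xi_x(s)=\prod_{r=R+1}^{R_0}\kappa_x^{c_r,r}(U_r).$$
Summing over $U_{R+1}$, then over $U_{R+2}$, and so on, we find that $\|\xi_x\|_2=1$. In the same way, \eqref{eq:affinity} gives for $d(x,x')\le m$
$$\langle\xi_x,\xi_{x'}\rangle\ge\prod_{r>R}\Big(1-\frac{32N^3m^2}{(r-1)^2}\Big)\ge1-\frac{64N^3m^2}{R}=\frac12 .$$

Finally, take $\phi,\psi$ as in \eqref{eq:perron}, and put $\phi_s(v)=\phi(v)\xi_{\bar v}(s)$ and $\psi_s(v)=\psi(v)\xi_{\bar v}(s)$. Then
$$\sum_s\langle F_\V\psi_s,\phi_s\rangle\ge\tfrac12\|\V\|,\qquad\sum_s\|\phi_s\|_2\|\psi_s\|_2\le1 .$$
So for some $s$, the walks of $\V$ from the support of $\phi_s$ to the support of $\psi_s$ form a system of norm at least $\|\V\|/2$. An endpoint $v$ of such a walk has $\xi_{\bar v}(s)>0$. Applying (D2) repeatedly gives $\bar v\in E(c_R,R)$.
\end{proof}

\section{Rapid decay for Garside groups}
\begin{theorem}\label{thm:garside}
Let $G$ act on a Garside lattice $L$ with stabilizers of order at most $b$, and let $x_0\in L$. Then $G$ has rapid decay with respect to $\ell(g)=d(x_0,gx_0)$. In particular, every finitely generated subgroup of a Garside group has rapid decay.
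\end{theorem}

The action need not be cocompact and the intervals of $L$ may be infinite. This generality is needed for Euclidean Artin groups.

The main step does not involve the action. Let $v\mapsto\bar v$ be a map $G\to L$ and $\V$ a system of length $k$. For $w\in\V$ put $M(w)=\bar v_0\vee\bar v_k$. For a walk $\omega$ in an iterated double of $\V$, let $M(\omega)$ be the join of the values of $M$ on its constituents.

\begin{proposition}\label{prop:join}
Let $m\ge1$ be an integer such that $d(\bar v_0,\bar v_k)\le m$ for all walks in $\V$, and put $R=128N^3m^2$. Then there is a system $\W$, obtained from a subsystem of $\V$ by $j\le N$ doubles, such that $M$ is constant on $\W$ and
$$\|\W\|\ge(\|\V\|/32R)^{2^j}.$$
\end{proposition}
\begin{proof}
For $x\le c$ in $L$, let $\rho(x,c)$ be the largest number of elements in a chain contained in an interval
$$[\,x\vee(c'-1),\,c'\,],\qquad\text{where } x\le c'\le c .$$
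Thus $1\le\rho(x,c)\le N$. Say that a system is \emph{of level $h$} if there is $c\in L$ such that all its walks satisfy $c-R\le M(\omega)\le c$ and $\rho(M(\omega),c)\le h$. By Proposition \ref{prop:loc}, $\V$ has a subsystem of level $N$ and norm at least $\|\V\|/2$. No system is of level $0$. By \eqref{eq:doubles}, it suffices to show that a system of level $h$ has a $16R$-double which is of level $h-1$, or on which $M$ is constant.

Assign to $\omega$ the word
$$M(\omega)\vee(c-1),\quad M(\omega)\vee(c-2),\quad\dots,\quad M(\omega)\vee(c-R)=M(\omega).$$
Let $\sigma$ and $\D$ be given by Proposition \ref{prop:words}, and let $t$ be the length of $\sigma$. If $t=R$, then $M$ is constant on $\D$, equal to the last letter of $\sigma$.

Suppose that $t<R$. Let $c_1$ be the last letter of $\sigma$, or $c_1=c$ if $t=0$. Let $x$ and $x'$ be the values of $M$ on the halves of a walk in $\D$. Then $c_1=x\vee(c-t)=x'\vee(c-t)$, so that $c_1-R\le x\vee x'\le c_1\le c$. Moreover $x\vee(c_1-1)=x\vee(c-t-1)$ is the next letter of the first word, and similarly for $x'$. Hence
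\begin{equation}\label{eq:differ}
x\vee(c_1-1)\ne x'\vee(c_1-1).
\end{equation}
Now let $x\vee x'\le c'\le c_1$. The elements $y=x\vee(c'-1)$ and $y'=x'\vee(c'-1)$ are distinct, since joining them with $c_1-1$ gives the two sides of \eqref{eq:differ}. So $y\vee y'$ is strictly larger than one of them, say $y$. Any chain in $[y\vee y',c']$ can be extended by $y$ to a longer chain in $[y,c']$, and therefore has at most $h-1$ elements. Thus $\rho(x\vee x',c_1)\le h-1$, and $\D$ is of level $h-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:garside}]
Let $f$ be supported in $\{\ell\le n\}$ and put $\bar v=vx_0$. Apply Proposition \ref{prop:join}, with $m=n$, to a system of length one and norm at least $\lambda/2$. We obtain a system $\W$ of length $k\le2^N$ and norm at least $(\lambda/64R)^k$, on which $M$ has a constant value $c$.

If $\omega$ and $g\omega$ lie in $\W$, then $gc=gM(\omega)=M(g\omega)=c$. So each orbit meets $\W$ at most $b$ times, and Lemma \ref{lem:count} gives $(\lambda/64R)^k\le b\lambda^{k-1}\|f\|_2$. That is,
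$$\|f\|_*\le b\,(2^{13}N^3n^2)^{2^N}\|f\|_2 .\qedhere$$
\end{proof}

\section{Rapid decay for Helly groups}
\begin{theorem}\label{thm:helly}
Let $G$ act on a Helly graph $X$ with degrees at most $q$, with vertex stabilizers of order at most $b$, and let $x_0\in X$. Then $G$ has rapid decay with respect to $\ell(g)=d(x_0,gx_0)$. In particular, every Helly group has rapid decay.
\end{theorem}

In a Helly graph there is no smallest ball containing a given finite set, and the set of possible centres may be large. We shall shrink this set in a bounded number of stages. Progress is measured by the \emph{thickness} of a round set $Z$,
$$\tau(Z)=\max_{z\in Z}|Z\cap B(z,2)|,\qquad 1\le\tau(Z)\le q^2+1 .$$
A map $\Phi$ from a system $\V$ to a $G$-set is \emph{equivariant} if $\Phi(gw)=g\Phi(w)$ whenever $w$ and $gw$ both lie in $\V$. Fix an integer $R\ge1$. A \emph{frame of thickness $\tau$} on $\V$ is an equivariant family of round sets $Z(w)$, $w\in\V$, of diameter at most $2R$ and thickness at most $\tau$, which have a vertex in common.

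\begin{proposition}\label{prop:stage}
Let $\V$ have a frame of thickness $\tau$. Then there is a system $\W$, obtained from $\V$ by at most $q+1$ successive $32R$-doubles, for which one of the following holds:
\begin{itemize}
\item[(a)] there is an equivariant map from $\W$ to $X$ with image in a ball of radius $1$;
\item[(b)] $\W$ has a frame of thickness $\tau-1$.
\end{itemize}
\end{proposition}

We first set up some notation. Since $G$ acts freely on walks, we can choose vertices $p(w)\in Z(w)$ equivariantly. Let $\omega$ be a walk of $\V$ or of an iterated double, with constituents $w_i$. Put
$$Z(\omega)=\bigcap_iZ(w_i),\qquad Q(\omega,r)=\bigcap_iB(p(w_i),r).$$
A \emph{state} of $\omega$ is a pair $(c,r)$ with $r\ge1$ and $c\in Z(\omega)\cap Q(\omega,r)$. The possible moves from this state form the set
$$D(\omega;c,r)=B(c,1)\cap Q(\omega,r-1).$$
We say that $\omega$ is \emph{blocked} at $(c,r)$ if $D(\omega;c,r)$ does not meet $Z(\omega)$. A state $(c',r')$ is \emph{later} than $(c,r)$ if $d(c,c')\le r-r'$. This relation is reflexive and transitive.

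If $\eta$ has halves $\omega$ and $\omega'$, then each of the sets $Z$, $Q$ and $D$ for $\eta$ is the intersection of those for $\omega$ and $\omega'$. In particular, the states of $\eta$ are the common states of its halves.

The first lemma says that a disagreement between the halves persists.

\begin{lemma}\label{lem:persist}
Let $\eta$ have halves $\omega$ and $\omega'$, in either order. Let $(c,r)$ and $(c',r')$ be states of $\eta$, the second later than the first. If $D(\omega;c,r)\not\subset D(\omega';c,r)$ and $D(\eta;c',r')\ne\varnothing$, then $D(\eta;c',r')\subsetneq D(\omega;c',r')$.
\end{lemma}
\begin{proof}
Take $u\in D(\omega;c,r)\setminus D(\omega';c,r)$. Consider the balls $B(c',1)$ and $B(p(w_i),r'-1)$, for the constituents $w_i$ of $\omega$. They have a common vertex, as $D(\eta;c',r')$ is nonempty. Each of them meets $B(u,r-r')$, because $d(u,c')\le1+r-r'$ and $d(u,p(w_i))\le r-1$. By the Helly property there is $u'\in D(\omega;c',r')$ with $d(u,u')\le r-r'$.

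If $u'$ were in $Q(\omega',r'-1)$, then $u$ would be in $Q(\omega',r-1)$, hence in $D(\omega';c,r)$. So $u'\notin D(\eta;c',r')$.
\end{proof}

The second lemma says that being blocked reduces the thickness.

\begin{lemma}\label{lem:blocked}
If $\omega$ is blocked at a state $(c,r)$ with $r\ge2$, then $Z'=Z(\omega)\cap Q(\omega,r)$ has thickness at most $\tau-1$.
\end{lemma}
\begin{proof}
Write $p_i=p(w_i)$. The round sets $B(c,1)$, $Z(\omega)$ and $B(p_i,r-1)$ have no common vertex, so two of them are disjoint. The first one meets all the others. Hence some $B(p_i,r-1)$ misses either $Z(\omega)$ or some $B(p_j,r-1)$. In the second case $d(p_i,p_j)\ge2r-1$, so $B(p_i,r-2)$ misses $B(p_j,r)$. In both cases
$$B(p_i,r-2)\cap Z'=\varnothing .$$
Let $z\in Z'$. The round sets $B(z,2)$, $Z(w_i)$ and $B(p_i,r-2)$ meet pairwise, because $Z(w_i)$ contains $z$ and $p_i$, and $d(z,p_i)\le r$. A common vertex of the three lies in $Z(w_i)\cap B(z,2)$ but not in $Z'$. As $Z'\subset Z(w_i)$, we get $|Z'\cap B(z,2)|\le\tau-1$.
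\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stage}]
Let $(c,r)$ be a state of $\omega$. Put $\rho(\omega;c,r)=0$ if $\omega$ is blocked there. Otherwise let $\rho(\omega;c,r)$ be the maximum of $|D(\omega;c',r')|$ over the states of $\omega$ later than $(c,r)$; this lies between $1$ and $q+1$. Say that a system is \emph{of level $h$} if its walks have a common state $(c,r)$, with $r\le2R$, at which $\rho\le h$. The system $\V$ is of level $q+1$, as we may take for $c$ a common vertex of the frame and $r=2R$.

We claim that a system of level $h\ge1$ has a $32R$-double which either is of level $h-1$ or has a common state with $r=1$.

To see this, assign a word to each $\omega$ as follows. Start at the common state. While the current state $(c,r)$ has $r\ge2$ and $\omega$ is not blocked there, write down the letter $D=D(\omega;c,r)$ and move to $(\gamma(c,D),r-1)$. By \eqref{eq:gate} we have $\gamma(c,D)\in D\cap Z(\omega)$. So the new pair is a state of $\omega$, it is later than the old one, and $\rho$ has not increased. The word has length at most $2R$, and the current state depends only on the letters written so far.

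Apply Proposition \ref{prop:words}. The word $\sigma$ leads to a state $(c_1,r_1)$, which is common to all walks $\eta\in\D$ and to their halves $\omega,\omega'$. The halves have $\rho\le h$ at this state. If $r_1=1$ we are done, so let $r_1\ge2$. If $\eta$ is blocked at $(c_1,r_1)$, then $\rho(\eta;c_1,r_1)=0\le h-1$. If not, neither half is blocked, so both words continue after $\sigma$, and they do so with different letters. After exchanging the names of the halves if necessary, $D(\omega;c_1,r_1)\not\subset D(\omega';c_1,r_1)$. By Lemma \ref{lem:persist}, $\rho(\eta;c_1,r_1)\le\rho(\omega;c_1,r_1)-1\le h-1$. This proves the claim.

After at most $q+1$ doubles we thus reach a system $\W$ with a common state $(c,r)$ such that either $r=1$, or $r\ge2$ and every walk is blocked. In the first case (a) holds, for the map sending $\omega$ to $p(w_1)$, where $w_1$ is its first constituent. In the second case the sets $Z(\omega)\cap Q(\omega,r)$ are round, equivariant, of diameter at most $2R$, and contain $c$. By Lemma \ref{lem:blocked} they form a frame of thickness $\tau-1$.
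\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:helly}]
Let $f$ be supported in $\{\ell\le n\}$, and put $\bar v=vx_0$ and $R=128(q+2)^3n^2$. By Proposition \ref{prop:loc} there is a system $\V$ of length one and norm at least $\lambda/4$ whose endpoints map into a ball of radius $R$. The balls $Z(w)=B(\bar v_0,R)$ form a frame of thickness $q^2+1$ on $\V$.

There are no frames of thickness $0$, so case (a) occurs after at most $q^2+1$ applications of Proposition \ref{prop:stage}. By \eqref{eq:doubles}, the resulting system $\W$ has length $k\le2^{(q+1)(q^2+1)}$ and norm at least $(\lambda/128R)^k$. A ball of radius $1$ has at most $q+1$ vertices, so (a) implies that each orbit meets $\W$ at most $b(q+1)$ times. Lemma \ref{lem:count} now gives
$$\|f\|_*\le b(q+1)(128R)^k\|f\|_2 .\qedhere$$
\end{proof}

\section{Rapid decay for Artin groups}
Let $(W,S)$ be a Coxeter system of finite rank, with labels $m_{st}$. Its \emph{Artin group} $A$ is generated by $S$, with the relations $sts\cdots=tst\cdots$, each side having $m_{st}$ letters, for all $s\ne t$ with $m_{st}<\infty$. For $T\subset S$, the subgroup $A_T$ generated by $T$ is the Artin group of $(W_T,T)$ \cite{vdL}. Call $T$ \emph{complete} if $m_{st}<\infty$ for all $s,t\in T$. If instead $m_{st}=\infty$ for some $s,t\in T$, then
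\begin{equation}\label{eq:amalgam}
A_T=A_{T\setminus\{s\}}*_{A_{T\setminus\{s,t\}}}A_{T\setminus\{t\}} .
\end{equation}

\begin{theorem}\label{thm:artin}
Suppose that $A_T$ embeds in a Garside group for every complete $T\subset S$. Then $A$ has rapid decay.
\end{theorem}

We use the retractions $\pi_T:A\to A_T$ of Charney and Paris \cite{CP}; see also \cite[Section 2]{BP}. They are maps of sets, defined as follows. A word in $S^{\pm1}$ is read from the left, and each letter is either deleted or replaced by a letter of $T^{\pm1}$. The choice depends only on the letter and on the coset $W_Tu$, where $u\in W$ is the image of the preceding prefix. Letters of $T^{\pm1}$ are kept when $u\in W_T$. The cited result is that the element of $A_T$ so obtained depends only on the element of $A$ represented by the word. It follows that
\begin{equation}\label{eq:retraction}
\pi_T(av)=a\,\pi_T(v)\quad\text{for } a\in A_T,\ v\in A,
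\end{equation}
and that $\pi_T$ is $1$-Lipschitz for the word metrics.

\begin{proof}[Proof of Theorem \ref{thm:artin}]
Let $f$ be supported in the ball of radius $n$ of $A$. Below, ``bounded'' and ``polynomial'' refer to bounds that depend only on $A$ and on embeddings as in the statement, which we fix. Call a system of length $k$ \emph{good} if $k$ is bounded and its norm is at least $\lambda^k$ divided by a polynomial in $n$. Define
$$I(\V)=\{g\in A: g\V\cap\V\ne\varnothing\}.$$
This set can only shrink when we pass to a subsystem or to a double, and $I(a^{-1}\V)=a^{-1}I(\V)a$.

Suppose that $\V$ is good and $I(\V)\subset A_T$. Such a system exists for $T=S$. Let $A_T$ act on a Garside lattice $L$ with a base point $x_0$, and put $\bar v=\pi_T(v)x_0$. The endpoints of a walk in $\V$ satisfy $d(\bar v_0,\bar v_k)\le Cn$ with $C$ bounded. So Proposition \ref{prop:join} yields a good system $\W$ on which $M$ has a constant value $c$. We have $I(\W)\subset A_T$, and by \eqref{eq:retraction} every element of $I(\W)$ fixes $c$.

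If $T$ is not complete, take $L=L(Y)$, where $Y$ is the Bass-Serre tree of \eqref{eq:amalgam}, coloured by the two orbits of vertices. The stabilizer of $c$ is $aA_{T'}a^{-1}$ for some $a\in A_T$ and $T'\subsetneq T$. Then $a^{-1}\W$ is good and $I(a^{-1}\W)\subset A_{T'}$.

After at most $|S|$ such steps, $T$ is complete. Now take for $L$ a Garside group containing $A_T$. The action is free, so we get a good system $\W$ with $I(\W)=\{1\}$. Lemma \ref{lem:count}, with $b=1$, bounds $\lambda$ by a polynomial in $n$ times $\|f\|_2$.
\end{proof}

Artin groups of spherical type are Garside groups, by Brieskorn and Saito \cite{BS} and Deligne \cite{Del}. McCammond and Sulway \cite{MS} embedded every irreducible Euclidean Artin group in a Garside group of infinite type. Delucchi, Paolini and Salvetti \cite{DPS} proved that Artin groups of rank three are Garside groups, again possibly of infinite type. Recall also that $A$ is of \emph{FC type} if all complete subsets are spherical. Taking direct products, we obtain the following.

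\begin{corollary}\label{cor:artin}
An Artin group has rapid decay if every irreducible component of every complete subset is spherical, Euclidean or of rank three. In particular, all Artin groups of spherical, Euclidean or FC type, and all Artin groups of rank three, have rapid decay.
\end{corollary}

\section{$K$-theory and amenable subgroups}\label{sec:K}
Let $G$ be finitely generated, with word length $\ell$. Let $H^s(G)$ be the completion of $\C G$ for the norm $\|(1+\ell)^sf\|_2$. If $G$ has rapid decay and $s$ is large, then $H^s(G)$ is a dense Banach subalgebra of $C^*_r(G)$ with the same $K$-theory \cite{Laf00}. Its norm depends only on $|f|$, so it is an unconditional completion in the sense of \cite{Laf02}. Lafforgue proved that the assembly map into the $K$-theory of any unconditional completion is bijective for a large class of groups, which includes those acting properly and cocompactly on a CAT(0) space (\cite{Laf02}; see also \cite{CR,Cha}).

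\begin{corollary}\label{cor:K}
Let $G$ be a finitely generated subgroup of a Helly group, of a Garside group, or of an Artin group as in Theorem \ref{thm:artin}. For large $s$, the inclusion induces an isomorphism
$$K_*(H^s(G))\cong K_*(C^*_r(G)).$$
Hence $G$ satisfies the Baum-Connes conjecture if and only if the assembly map for $H^s(G)$ is bijective. This is the case if $G$ acts properly and cocompactly on a CAT(0) space.
\end{corollary}

For example, let $A$ be of FC type, with spherical subsets of rank at most three. It acts properly and cocompactly on a CAT(0) space \cite{Bell}. Its Salvetti complex, which has one Coxeter cell for each spherical subset, is a classifying space \cite{CD} of dimension at most three. Corollary \ref{cor:K} and the Atiyah-Hirzebruch spectral sequence give
$$K_0(C^*_r(A))\cong\Z\oplus H_2(A;\Z),\qquad K_1(C^*_r(A))\cong H_1(A;\Z)\oplus H_3(A;\Z).$$

We end with a group-theoretic consequence.

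\begin{corollary}
A finitely generated amenable subgroup of a Helly group is virtually abelian. A finitely generated amenable subgroup of a Garside group, or of an Artin group as in Theorem \ref{thm:artin}, is virtually nilpotent.
\end{corollary}
\begin{proof}
The subgroup has rapid decay, so it has polynomial growth \cite{Jol}. By Gromov's theorem it is virtually nilpotent. Helly groups are biautomatic \cite{CCGHO}, and polycyclic subgroups of biautomatic groups are virtually abelian \cite{GS}.
\end{proof}

\end{document}
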